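\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Kk}{\mathbb K}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Vv}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Non-vanishing for nef anticanonical divisors]{Non-vanishing for nef anticanonical divisors of numerical dimension one in positive characteristic}
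\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nef anticanonical divisor of numerical dimension one on a smooth projective variety has an effective multiple, in every dimension and every characteristic $p>0$. We also prove that a nef canonical divisor of numerical dimension one on such a variety is numerically effective.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety with $-K_X$ nef. Two basic problems are to describe the Albanese morphism $a_X$ and to decide whether a multiple of $-K_X$ has a section. Over the complex numbers, see \cite{Cao19} for the first and \cite{LMPTX22,Mul23} for the second.

In positive characteristic, the first problem was treated for fibers with mild singularities in \cite{PZ19,Eji23}, and the surjectivity of $a_X$ was proved in \cite{EP23}. Gao, Li and Zhang \cite{GLZ25} described $X$ when $a_X$ has relative dimension one and $K_X\not\equiv0$, allowing non-reduced fibers. In that case $\nu(X,-K_X)=1$, and they deduced from their description that $|-2K_X|\neq\emptyset$. Fan and Zhang \cite{FZ26} have since proved that $a_X$ is always locally trivial after an isogeny, and that $-K_X$ is semiample if it is numerically semiample. This settles non-vanishing in numerical dimension zero. In positive numerical dimension, these results produce no section when the Albanese variety is trivial.

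We settle the case of numerical dimension one.

\begin{theorem}\label{thm: 1}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$. If $-K_X$ is nef and $\nu(X,-K_X)=1$, then $h^0(X,-mK_X)>0$ for some $m>0$.
\end{theorem}

There is no condition on $p$, on the dimension or on the singularities of any fiber. The proof uses neither resolution of singularities nor the minimal model program. Most of it takes place in a more general setting.

\medskip
\begin{quotation}
\noindent{\bf (Setting $\dagger$)} $X$ is a smooth projective variety of dimension $n$ over an algebraically closed field $k$ of characteristic $p>0$, and $N$ is a Cartier divisor such that
\begin{enumerate}
\item $N$ is nef and $\nu(X,N)=1$, and
\item $tN-K_X$ is nef for some integer $t\geq0$.
\end{enumerate}
\end{quotation}
\medskip

\begin{theorem}\label{thm: 2}
In {\bf (Setting $\dagger$)}, $N$ is numerically equivalent to an effective $\Qq$-divisor.
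\end{theorem}

This applies to $N=K_X$ on every smooth minimal model of numerical dimension one, uniruled or not. It also applies to every nef divisor of numerical dimension one on a smooth variety with $K_X\equiv0$. For non-vanishing and abundance on threefolds, see \cite{XZ19,BWX26,OAI26b,Du26}. We do not settle the case $\nu\geq2$: the hypothesis $\nu=1$ is essential in Lemma \ref{lem: null} and Proposition \ref{prop: jets}.

The proof of Theorem \ref{thm: 2} has two parts. First we show that the canonical divisor of the base $Y$ of the nef reduction has degree zero for a suitable $N$-trivial polarization, however wild the fibers are. As in \cite{PZ19,EP23}, the Frobenius trace is used to pass from effectivity to nefness. Next we study linear relations among Frobenius jets on $Y\times Y$ and their behavior along the diagonal. These force a multiple of $N$ to be highly divisible by $p$ modulo divisors of degree zero, and the Hodge index theorem finishes the proof. The idea of comparing jets on and off the diagonal of a $\mathbb P^1$-bundle over $Y\times Y$ comes from the proof of non-vanishing in characteristic zero \cite{OAI26a,LA26}. We also adapt the multiplicity gap argument of \cite{EKL95}, the Hilbert function estimates of \cite{CP99}, and the torus weight argument of \cite{Mul23}.

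Section \ref{sec: pre} collects preliminary lemmas. Section \ref{sec: red} sets up the nef reduction and estimates jets on its base. Section \ref{sec: base} bounds the canonical divisor of the base. Theorems \ref{thm: 2} and \ref{thm: 1} are proved in Sections \ref{sec: num} and \ref{sec: lin}.

\section{Preliminary}\label{sec: pre}

\subsection{Notation and convention}
Both theorems may be checked after extending $k$, so we assume that $k$ is uncountable. A divisor is \emph{numerically effective} if it is numerically equivalent to an effective $\Qq$-divisor. We write $F$ for the absolute Frobenius and $F^e_*D$ for $F^e_*\Oo(D)$, and we put $q=p^e$, $q'=p^{e'}$, $q_i=p^{e_i}$. On a normal variety $Y$ of dimension $d$, the generic fiber of $F^e_*D$ is $k(Y)^{1/q}$, and duality gives
\begin{equation}\label{eq: c1}
c_1(F^e_*D)\sim_\Qq q^{d-1}\Big(D+\frac{q-1}{2}K_Y\Big).
\end{equation}

Fixed ample divisors $A$ are taken so large that $lA+N$ is very ample and has no higher cohomology for all $l\geq1$ and all nef $N$. This is possible by Fujita vanishing. If $N$ is nef with $\nu(Y,N)=1$, then $N^2\equiv0$. By Riemann--Roch, $h^0(lA+mN)$ is then an affine function of $m\geq0$. After enlarging $A$, there is $c>0$ with
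\begin{equation}\label{eq: RR}
h^0(Y,lA+mN)\geq c\,l^{d-1}m\qquad(l\geq1,\ m\geq0).
\end{equation}

\subsection{Degrees and slopes}
A \emph{degree} on a normal projective variety $Y$ is a homomorphism $\Cl(Y)\to\mathbb R$ which is non-negative on effective divisors. It defines degrees and slopes of torsion-free sheaves. An upper bound for the slopes of all subsheaves is inherited by extensions, and in particular by direct sums.

\begin{lemma}\label{lem: slope}
Let $\Ss$ have minimal rank among the subsheaves of slope $>\sigma$ of a torsion-free sheaf. Then every nonzero torsion-free sheaf generically generated by images of $\Ss$ has slope $>\sigma$.
\end{lemma}
\begin{proof}
By minimality, all nonzero torsion-free quotients of $\Ss$ have slope $>\sigma$. The sheaf in question has a filtration whose graded pieces contain such quotients with full rank.
\end{proof}

\subsection{Multiplicities and interpolation}
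We use the following form of B\'ezout's inequality. Let $D$ be ample on a projective variety $V$ of dimension $r$. Let $W$ be an irreducible component, of codimension $c$, of the common zero set of some sections of $D$, all of order at least $s$ along $W$. Then
\begin{equation}\label{eq: Bezout}
s^c\cdot\mult_W(V)\cdot(D^{r-c}\cdot W)\leq D^r.
\end{equation}
To see this, cut successively by $c$ general members, discarding the components which do not contain $W$.

The next lemma uses the trace in the manner of \cite{MS14}.

\begin{lemma}\label{lem: interp}
Let $Z$ be a normal projective variety of dimension $r$ over an algebraically closed field of characteristic $p$, and let $D,D'$ be ample. Let $\mathfrak b$ be the ideal of $r$ sections of $D$, and let $\Sigma$ be a finite set of smooth points which are isolated zeros of $\mathfrak b$. Suppose that some map $\omega_Z\to\Oo_Z(D')$ is an isomorphism along $\Sigma$. Then $H^0(Z,rD+2D')$ surjects onto $\bigoplus_{z\in\Sigma}\Oo_{Z,z}/\mathfrak b$.
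\end{lemma}
\begin{proof}
Choose an invertible $\omega'\subset\omega_Z$ which agrees with $\omega_Z$ along $\Sigma$. On the blow-up of $\mathfrak b$, with exceptional divisor $E$, the divisor $r(D-E)+D'$ is ample. By Serre vanishing, for $q\gg0$ the sections of $\omega'(q(rD+D'))$ surject onto $\bigoplus_{z\in\Sigma}\Oo_{Z,z}/\mathfrak b^{rq}$. The trace $F^e_*\omega_Z\to\omega_Z$ is surjective along $\Sigma$, and $\mathfrak b^{rq}\subset\mathfrak b^{[q]}$. Hence the sections of $\omega_Z(rD+D')$ surject onto $\bigoplus_{z\in\Sigma}\Oo_{Z,z}/\mathfrak b$. Now compose with $\omega_Z\to\Oo_Z(D')$.
\end{proof}

\subsection{Frobenius direct images along curves}
Let $u:C\to Y$ be a morphism from a smooth projective curve. For a coherent sheaf $\Ee$ on $Y$, let $\lambda(\Ee)$ be the supremum of the $x\in\Qq$ such that $u^*\Ee/\text{torsion}$, twisted by a $\Qq$-divisor of degree $-x$, is nef. Then $\lambda(\Ee\otimes\Ee')\geq\lambda(\Ee)+\lambda(\Ee')$. Also $\lambda(\Ee')\geq\lambda(\Ee)$ if some map $\Ee\to\Ee'$ is surjective at a point of $u(C)$.

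\begin{lemma}\label{lem: twist}
Let $M$ be a Cartier divisor such that $F^e_*M$ is generated by global sections at a point of $u(C)$. Then $q\,\lambda(F^e_*D)\geq(D-2M)\cdot C$ for every Cartier divisor $D$.
\end{lemma}
\begin{proof}
Let $\pi:\Gamma\to C$ be the spectrum of $u^*F^e_*\Oo_Y/\text{torsion}$. It is finite, flat and a homeomorphism. The divisor $D$ defines a line bundle $D_\Gamma$ with $\pi_*D_\Gamma=u^*F^e_*D/\text{torsion}$ and $D_\Gamma^{q}=\pi^*u^*\Oo_Y(D)$. After a finite base change, there is a line bundle $T$ on $C$ of degree $(D-2M)\cdot C/q$. Then $D_\Gamma\otimes M_\Gamma^{-2}\otimes\pi^*T^{-1}$ has degree zero, so it lies in the irreducible group $\Pic^0(\Gamma)$.

Fix a rational $\eta>0$. Since ampleness is open, the set
\[
U=\{\Ll\in\Pic^0(\Gamma):\lambda(\pi_*(M_\Gamma\otimes\Ll))>-\eta\}
\]
is open, and it contains $\Oo_\Gamma$. Thus $U\cdot U=\Pic^0(\Gamma)$. For suitable $\Ll_1,\Ll_2\in U$ we obtain a surjection
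\[
\pi_*(M_\Gamma\otimes\Ll_1)\otimes\pi_*(M_\Gamma\otimes\Ll_2)\otimes T\to\pi_*D_\Gamma.
\]
Hence $\lambda(F^e_*D)\geq\deg T-2\eta$.
\end{proof}

\subsection{Inseparable extensions of function fields}

\begin{lemma}\label{lem: field}
Let $L/K$ be a finitely generated extension of characteristic $p$, with $K$ algebraically closed in $L$. For $q\gg0$, the field $K^{1/q}L$ is separable over $K^{1/q}$, and $L^{1/q}\cap K^{\rm perf}L=K^{1/q}L$.
\end{lemma}
\begin{proof}
The first assertion is standard and says that $KL^q$ is separable over $K$. Fix one such field $L_1=KL^{q_1}$, so that $K^{\rm perf}L_1=K^{\rm perf}\otimes_KL_1$. For $q\geq q_1$ put $H_q=L\cap K^{\rm perf}L^q$. The finite-dimensional $L_1$-subspaces $L_1H_q$ of $K^{\rm perf}\otimes_KL_1$ decrease, and so stabilize. The stable subspace is defined over $KL^q$ for all large $q$, hence over $\bigcap_qKL^q$. This intersection is $K$, because an element of the function field $\overline KL$ with $q$-th roots for all $q$ is constant. The stable subspace is therefore spanned by elements of $K^{\rm perf}\cap L=K$. So $H_q=KL^q$ for $q\gg0$.
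\end{proof}

\section{The nef reduction and immediate consequences}\label{sec: red}

In Sections \ref{sec: red}--\ref{sec: num} we work in {\bf (Setting $\dagger$)} and assume, for a contradiction, that \emph{$N$ is not numerically effective}. In particular $n\geq2$. Fix an ample divisor $A$ on $X$ and put $\alpha=N\cdot A^{n-2}$.

\subsection{Divisors of degree zero}

\begin{lemma}\label{lem: null}
The class of $N$ and the classes of the prime divisors $D$ with $\alpha\cdot D=0$ are linearly independent in $N^1(X)_\Qq$.
\end{lemma}
\begin{proof}
A nontrivial relation has the form $cN\equiv D_1-D_2$, where $D_1,D_2$ are effective, not both zero, have no common component, and satisfy $\alpha\cdot D_i=0$. Then $D_i^2\cdot A^{n-2}=D_1\cdot D_2\cdot A^{n-2}\geq0$. By the Hodge index theorem each $D_i$ is numerically proportional to $N$. So $N$ is numerically effective, a contradiction.
\end{proof}

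\subsection{A model of the nef reduction}
By \cite{BCE02} and \cite[Theorem 2.9]{CTX15}, a dense open subset of $X$ admits a proper fibration such that $N$ is numerically trivial on very general fibers, and every $N$-trivial curve through a very general point lies in a fiber. Choose a normal projective model $Y$ of the base over which the closure $\overline X\subset X\times Y$ of the graph is flat. This property persists on higher models. Let $X'$ be the normalization of $\overline X$, with projections
\[
\mu:X'\to X,\qquad f:X'\to Y.
\]
Put $d=\dim Y$, $g=n-d$, $K=k(Y)$ and $L=k(X)$. The field $K$ is algebraically closed in $L$, and $\mu$ is an isomorphism along the generic fiber $G$ of $f$.

A multiple of $\mu^*N$ descends numerically to $Y$. This is clear if $g=0$. If $g>0$, flatness and nefness show that $N$ is numerically trivial on all fibers. For a smooth curve $C\to Y$, the Hodge index theorem shows that on each component of $\overline X_C$ the class of $N$ is a multiple of the fiber class. The multiples agree because the fibers are connected. Hence the Deligne pairing $N_Y=\langle N,A,\dots,A\rangle_{\overline X/Y}$ satisfies $f^*N_Y\equiv(A^g\cdot G)\,\mu^*N$.

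Since $f$ is equidimensional, $f^\sharp=\mu_*f^*$ is defined on Weil divisors of $Y$. We replace $N$ by $f^\sharp N_Y$ and write $N$ for $N_Y$ as well. Then $\nu(Y,N)=1$, and no $N$-trivial curve passes through a very general point of $Y$. We have $d\geq2$, as otherwise $N$ is ample on $Y$. After replacing $Y$ by the normalized blow-up of $\omega_Y$, we may also assume that
\begin{equation}\label{eq: Cartier}
f^\sharp K_Y\sim f^\sharp J\quad\text{for some Cartier divisor }J.
\end{equation}

Fix an ample divisor $H$ on $Y$ with $\mathcal Hom(\omega_Y,\Oo_Y(H))$ globally generated. We have two integer-valued degrees on $Y$:
\[
\deg_0D=\alpha\cdot f^\sharp D,\qquad\deg_1D=H^{d-1}\cdot D.
\]
Note that $\deg_0N=0$. Call a prime divisor $D\subset Y$ \emph{null} if $\deg_0D=0$. Only finitely many primes satisfy $f^\sharp D=0$. So, by Lemma \ref{lem: null}, there are finitely many null divisors, and there is a homomorphism
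\begin{equation}\label{eq: gamma}
\gamma:\Cl(Y)\to\mathbb Z\quad\text{vanishing on null divisors, with }\gamma(N)\neq0.
\end{equation}

\subsection{Jets at a very general point}
Let $y\in Y$ be very general.

\begin{proposition}\label{prop: jets}
There are $l_0$ and $c>0$ such that, for all large $m$, some $d$ sections of $l_0H+mN$ have order at least $cm^{1/d}$ at $y$ and have $y$ as an isolated common zero.
\end{proposition}
\begin{proof}
We choose powers $1=q_1<\dots<q_d$ of $p$ recursively. Given $q_i$, choose $l_i\geq1$ and a map $F^{e_i}_*H\to\Oo_Y(l_iH)^{\oplus}$ which is fiberwise injective on the smooth locus. Since $N^2\equiv0$, there is $C_i\geq1$ with $(l_iH+xN)^d\leq C_ix$ for all $x\geq1$. Take $q_{i+1}>(C_i+d)q_i$.

By \eqref{eq: RR}, there is a nonzero section $s$ of $H+q_dmN$ of order at least $c'm^{1/d}$ at $y$. View it as a section of $F^{e_i}_*H\otimes\Oo_Y(m_iN)$, where $m_i=q_dm/q_i$. Its zero set in the smooth locus is
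\[
Z_i=\{z:s\in\mathfrak m_z^{[q_i]}\}.
\]
This set is cut out by sections of $D_i=l_iH+m_iN$. Writing $s=\sum x^Is_I^{q_i}$ in local coordinates, with all exponents less than $q_i$, we see that these sections have order at least $\mult_z(s)/q_i-d$ at $z$.

We have $Z_1\supset\dots\supset Z_d$ and $\dim Z_1\leq d-1$. If $\dim_yZ_d>0$, then some $Z_i$ and $Z_{i+1}$ share a component through $y$, with closure $W$ of dimension $v>0$. The divisor $N$ is not numerically trivial on $W$, so $D_i^v\cdot W\geq m_i$. Then \eqref{eq: Bezout} gives $(q_{i+1}/q_i-d)m_i\leq C_im_i$, a contradiction. So $y$ is isolated in $Z_d$, and we take $d$ general combinations of its equations.
\end{proof}

\begin{corollary}\label{cor: jets}
{\rm(i)} There is $l_1$ such that, for every $q$, the sections of some divisor $M_q=l_1H+m_qN$ generically generate $F^e_*M_q$. In particular $\delta=\deg_0M_q$ is independent of $q$.

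{\rm(ii)} There is $C_0>0$ such that, for all large $m$, the degree
\[
w_m=C_0\big(m^{1/d}\deg_0+\,m^{1/d-1}\deg_1\big)
\]
satisfies $\mult_yD\leq w_m(D)$ for every effective Weil divisor $D$.
\end{corollary}
\begin{proof}
(i) By Lemma \ref{lem: interp}, the sections of $(dl_0+2)H+dmN$ surject onto $\Oo_{Y,y}/\mathfrak m_y^{[q]}$ for $m\gg0$.

(ii) We may assume that $D$ is prime and contains $y$. Applying \eqref{eq: Bezout} to $D$ gives
\[
(cm^{1/d})^{d-1}\mult_yD\leq l_0^{d-1}\deg_1D+(d-1)l_0^{d-2}m\,(D\cdot N\cdot H^{d-2}).
\]
Fix $l$ and an effective divisor $E\sim l\mu^*A-f^*H$, independently of $y$. A component $D'$ of $f^{-1}(D)$ dominating $D$ contains a component of $f^{-1}(y)$, so it is not contained in $E$. Therefore
\[
D\cdot N\cdot H^{d-2}\leq D'\cdot N\cdot H^{d-2}\cdot A^g\leq l^{d-2}\,D'\cdot N\cdot A^{n-2}\leq l^{d-2}\deg_0D.\qedhere
\]
\end{proof}

\section{The canonical divisor of the base}\label{sec: base}

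The following inequality takes the place of a canonical bundle formula. The geometric generic fiber of $f$ may be non-reduced.

\begin{theorem}\label{thm: base}
We have $\deg_0K_Y\leq0$.
\end{theorem}

If $g=0$, then $f^\sharp K_Y\sim K_X$ and $\alpha\cdot K_X\leq t\,\alpha\cdot N=0$. We therefore assume $g>0$ in the proof.

\subsection{Setting}
Take a multiple $A_1$ of $A$ whose positive multiples have no higher cohomology on $G$, and whose section ring on $G$ is generated in degree one. Put $B=\kappa A_1$ for an integer $\kappa>(n+1)^2$. By Castelnuovo--Mumford regularity, $F^e_*\Oo_X\otimes\Oo_X(B)$ is globally generated for every $e$.

Let $\Lambda\subset N^1(X)_{\mathbb R}$ be spanned by the classes $f^\sharp J$ with $J$ Cartier. Since $g>0$, a pseudo-effective class $xB+v$ with $v\in\Lambda$ has $x\geq0$, and $B\notin\Lambda$. Define a functional $\beta$ on $\Lambda\oplus\mathbb RB$ by
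\[
\beta|_\Lambda=\alpha|_\Lambda,\qquad\beta(B)=-\inf\{\alpha\cdot v:v\in\Lambda,\ B+v\text{ is big}\}.
\]
The infimum is at least $-\alpha\cdot B$. By construction $\beta$ is non-negative on the pseudo-effective classes in its domain. As $B$ is big, the Hahn--Banach theorem extends $\beta$ to a functional on $N^1(X)_{\mathbb R}$ which is non-negative on all pseudo-effective classes. Thus $\beta$ is a degree on $X$, with
\begin{equation}\label{eq: beta}
\beta(N)=0,\qquad\beta(K_X)\leq0,\qquad\beta(f^\sharp K_Y)=\deg_0K_Y.
\end{equation}
The last equality uses \eqref{eq: Cartier}. We also apply $\beta$ to divisors on $Y$, through $f^\sharp$, and to divisors on birational models over $X$, through push-forward.

\subsection{Semistability of Frobenius direct images on $X$}

\begin{proposition}\label{prop: X}
We have $\beta(K_X)=0$. For every divisor $D$ on $X$ and every $e_0$, all subsheaves of $F^{e_0}_*D$ have $\beta$-slope at most $\beta(D)/q_0$.
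\end{proposition}
\begin{proof}
\emph{Step 1: a direct image.} For open $U\subset Y$ put
\[
\Vv^\infty(U)=H^0(f^{-1}(U)\setminus{\rm Exc}(\mu),B).
\]
This quasi-coherent sheaf is coherent on a dense open set and has generic fiber $H^0(G,B)$. It is finitely generated at the generic point of each prime $\Gamma$ with $f^\sharp\Gamma\neq0$. Indeed, the base change of $X'$ to $\widehat\Oo_{Y,\Gamma}$ is normal and connected. So the order along a non-exceptional divisor over $\Gamma$ gives a norm on the finite-dimensional space $H^0(G,B)\otimes\widehat K$, and the unit ball of such a norm is a lattice. Choose a coherent $\Vv\subset\Vv^\infty$ which equals $\Vv^\infty$ at all these points.

\emph{Step 2: the trace.} Fix $\eta>0$. By the definition of $\beta$, there are a $\Qq$-Cartier divisor $J$ on $Y$ and an effective $\Delta\sim_\Qq B+f^\sharp J$ with $\beta(\Delta)<\eta$. Take a large and divisible integer $c$ with
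\begin{equation}\label{eq: c}
\frac{c\beta(J)+2\delta}{c+1}<\beta(J)+\eta.
\end{equation}
Take $q\gg c$, and put $b=q-c-1$ and $J'=cJ+(q-1)tN$. Then
\[
qB+(1-q)K_X\sim(bB-f^\sharp J')+c\Delta+\big(B+(q-1)(tN-K_X)\big).
\]
The last summand is globally generated, because $tN-K_X$ is nef. Multiply by its sections and by an equation of $c\Delta$, and apply the trace of $X$. We obtain
\begin{equation}\label{eq: trace}
F^e_*\big(\Vv^{\otimes b}(-J')\big)^{\oplus}\longrightarrow\Vv^\infty.
\end{equation}

This map is generically surjective. To see this, put $B_0=(g+1)A_1$. The same operation defines a map
\[
F^e_*\Oo_G(qB_0-(c+1)B)^{\oplus}\longrightarrow\Oo_G(B_0),
\]
which is surjective since $X$ is smooth and all multiplicities of $c\Delta$ are less than $q$. Its source is $0$-regular with respect to $A_1$. So the image on global sections is a base point free subspace $W\subset H^0(G,B_0)$. Since $\kappa>(g+1)^2$, the Koszul complex shows that $W\cdot H^0(G,B-B_0)=H^0(G,B)$. Generic surjectivity follows from $v\Tr(s)=\Tr(v^qs)$ and the choice of $A_1$.

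The image of \eqref{eq: trace} is multiplied into $\Vv$ by an ideal whose zero set contains no prime $\Gamma$ with $f^\sharp\Gamma\neq0$. On a normal model $X''\to X'$, this ideal becomes $\Oo(-Z)$, where $Z$ is exceptional over $X$. Thus $\beta(Z)=0$.

\emph{Step 3: iteration along curves.} Fix a large integer $I$. Consider curves $C\to X''$ meeting a dense open set on which the finitely many generic surjections used below are surjective. Put
\[
h_i=-q_0q^i\,\lambda(F^{e_0+ie}_*\Vv)\qquad(0\leq i\leq I).
\]
Apply $F^{e_0+ie}_*$ to \eqref{eq: trace}. The multiplication maps $F_*\Ee\otimes F_*\Ee'\to F_*(\Ee\otimes\Ee')$ are surjective, so Lemma \ref{lem: twist} gives
\[
h_i\leq\frac bq\,h_{i+1}+\Big(\frac{J'+2M_{q_0q^{i+1}}}{q}+q_0q^iZ\Big)\cdot C.
\]
If $\Vv(H')$ is globally generated, the same lemma gives $h_I\leq(H'+2M_{q_0q^I})\cdot C$. Hence $h_0\leq\Theta_I\cdot C$ for a $\Qq$-Cartier divisor $\Theta_I$ independent of $C$, with
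\[
\beta(\Theta_I)=\Big(\frac bq\Big)^I(\beta(H')+2\delta)+\Big(1-\Big(\frac bq\Big)^I\Big)\frac{c\beta(J)+2\delta}{c+1}.
\]
By \eqref{eq: c}, this is less than $\beta(J)+\eta$ for large $I$.

The pull-back of $(F^{e_0}_*\Vv)^{\otimes q_0}$ generically generates $F^{e_0}_*(q_0B)=F^{e_0}_*\Oo_X\otimes\Oo_X(B)$, with poles only on the exceptional locus. After enlarging $X''$, we therefore have a $\Qq$-Cartier divisor $\Theta$ such that
\begin{equation}\label{eq: curves}
\beta(\Theta)<2\eta,\qquad\lambda(F^{e_0}_*\Oo_X)\geq-\Theta\cdot C
\end{equation}
for all curves meeting a dense open set.

\emph{Step 4: conclusion.} Write $\mathcal J=F^{e_0*}F^{e_0}_*\Oo_X=\Oo_X\oplus\mathfrak m$, where $\mathfrak m$ is the augmentation ideal. A torsion-free quotient $\mathcal R$ of $\mathfrak m^i/\mathfrak m^{i+1}$ is a quotient of $\mathcal J^{\otimes i}$. Pass to a model on which $\mathcal R$ becomes locally free modulo torsion. By \eqref{eq: curves}, the divisor $c_1(\mathcal R)+iq_0\rk(\mathcal R)\Theta$ is non-negative on movable curves. Such a divisor is pseudo-effective \cite[Theorem 2.22]{FL17}. Letting $\eta\to0$, we get $\beta(\mathcal R)\geq0$.

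On the other hand, $\beta(\mathcal J)\leq0$ by \eqref{eq: c1} and \eqref{eq: beta}. So $\beta(K_X)=0$, and each $\mathfrak m^i/\mathfrak m^{i+1}$ has degree zero and no subsheaf of positive degree. Since $F^{e_0*}F^{e_0}_*D$ is filtered by the sheaves $(\mathfrak m^i/\mathfrak m^{i+1})(D)$, the proposition follows.
\end{proof}

\subsection{Descent to the base}

\begin{proof}[Proof of Theorem \ref{thm: base}]
Let $\mathcal Q_e\subset F^e_*\Oo_X$ be the saturated subsheaf with generic fiber $K^{1/q}L$. Take $e$ so large that Lemma \ref{lem: field} applies. We claim that $\beta(\mathcal Q_e)=0$.

Otherwise $F^e_*\Oo_X/\mathcal Q_e$ has positive degree, by Proposition \ref{prop: X}. Choose $\sigma>0$ and a subsheaf $\Ss$ of this quotient as in Lemma \ref{lem: slope}. For $e'>e$, let $\mathcal Q'\subset F^{e'}_*f^\sharp M_{q'}$ be the saturated subsheaf with generic fiber $K^{1/q'}L$. It is generically generated by $H^0(Y,M_{q'})$, so $\beta(\mathcal Q')\geq0$. Multiplication by these sections gives a map
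\[
\Ss^{\oplus}\longrightarrow(F^{e'}_*f^\sharp M_{q'})/\mathcal Q'.
\]
By Lemma \ref{lem: field}, its generic image is a nonzero vector space over $K^{1/q'}L$. So its image has rank at least $\rk\mathcal Q'$, and it has slope greater than $\sigma$. The preimage in $F^{e'}_*f^\sharp M_{q'}$ has slope at least $\sigma/2$. Proposition \ref{prop: X} gives $\sigma/2\leq\delta/q'$, which fails for large $q'$. This proves the claim.

Let $\pi:W\to X$ be the normalization in $K^{1/q}L$, so that $\mathcal Q_e=\pi_*\Oo_W$. Outside codimension two, $W$ maps to the smooth locus of $Y^{1/q}$. Let $\mathcal A$ be the pull-back to $W$ of $\Oo_{Y^{1/pq}}$. By the separability in Lemma \ref{lem: field}, the map $\pi_*\mathcal A\to\mathcal Q_{e+1}$ is generically an isomorphism. Hence
\[
0=\beta(\mathcal Q_{e+1})\geq p^d\beta(\mathcal Q_e)+\beta(\pi_*c_1(\mathcal A))=\beta(\pi_*c_1(\mathcal A)).
\]
By \eqref{eq: c1}, $\pi_*c_1(\mathcal A)$ is a positive multiple of $f^\sharp K_Y$. We conclude by \eqref{eq: beta}.
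\end{proof}

\begin{corollary}\label{cor: Y}
We have $\deg_0K_Y=0$. There is a constant $C_1$ such that, for every Cartier divisor $D$ on $Y$ and every $e$, all subsheaves of $F^e_*D$ have $\deg_0$-slope at most $\deg_0(D)/q$ and $\deg_1$-slope at most $\deg_1(D)/q+C_1$.
\end{corollary}
\begin{proof}
Let $\deg$ be either degree, and let $\Ss\subset F^e_*D$ and $\sigma$ be as in Lemma \ref{lem: slope}. Suppose that $e'\geq e$ and that the sections of $M$ generically generate $F^{e'}_*M$. Since $K^{1/q'}$ is a field, the images of $\Ss$ generically generate $F^{e'}_*((q'/q)D+M)$. So \eqref{eq: c1} gives
\[
\sigma<\frac{\deg D}{q}+\frac{\deg M}{q'}+\frac{q'-1}{2q'}\deg K_Y.
\]
Take $M=M_{q'}$ for $\deg_0$ and $M=dq'H$ for $\deg_1$, and let $q'\to\infty$. With Theorem \ref{thm: base}, this gives the slope bounds. The case $D=0$, $e=0$ gives $\deg_0K_Y\geq0$.
\end{proof}

\section{Numerical non-vanishing}\label{sec: num}

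\subsection{Setting}
For each $m$ fix a power $q=q(m)\geq m$ of $p$, and put $M=H+mN$ and $\Kk=k(Y\times Y)$. Given $l\geq1$, set
\[
V_a=H^0(Y,lM+aqN)\subset K\qquad(a\geq0).
\]
Given also $R$ and a power $q_0$ of $p$, let $S\subset\Kk$ be the $\Kk^q$-span of the spaces $V_a\otimes V_a$ with $0\leq a\leq R$. For $b\in\mathbb Z/q_0$, let $S_b$ be the span of those with $a\equiv b\pmod{q_0}$.

The symbol $o(1)$ refers to $m\to\infty$, with $R$ and the constants $\eps,q_0,q_1$ below fixed. Since $d\geq2$,
\begin{equation}\label{eq: w}
w_m(M)=O(m^{1/d}),\qquad w_m(D)=o(1)\ \text{ for fixed $D$ with }\deg_0D=0.
\end{equation}
Apart from $y$, we make only countably many choices in this section. The point $y$ is very general with respect to all of them.

\subsection{Relations among Frobenius jets}
Counting dimensions produces relations among the spaces $V_a\otimes V_a$. We need relations between different residue classes modulo some $q_0$ which does not depend on $\eps$.

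\begin{proposition}\label{prop: overlap}
There is $q_0$ with the following property. For every $\eps>0$ there is $R$ such that, for infinitely many $m$ and some $l$ with $lm^{1/d}\leq\eps q$,
\[
\sum_{b\in\mathbb Z/q_0}\dim_{\Kk^q}S_b\geq2\dim_{\Kk^q}S.
\]
\end{proposition}
\begin{proof}
Let $Z$ be the base change to $\Kk^q$ of the bundle $\mathbb P(\Oo\oplus\Oo(qN)^{\boxtimes2})$ over $Y\times Y$. It has dimension $r=2d+1$. With $\tau$ a fiber coordinate, $Z$ carries an ample and globally generated divisor $\Ll(l,R)$ whose sections are the sums
\[
\sum_{a=0}^R\phi_a\tau^a,\qquad\phi_a\in\Kk^q\otimes V_a\otimes V_a.
\]
The generic point of $Y\times Y$, together with $\tau=1$, defines a closed point $P$ in the smooth locus of $Z$ with residue field $\Kk$. Evaluation at $P$ has image $S$.

\emph{Step 1: a stable base locus.} For rational $\eps>0$ put $l(\eps)=\lfloor\eps q/m^{1/d}\rfloor$. Let $\mathrm{Bs}(\eps,R)$ be the common zero set of the sections of $\Ll(l(\eps),R)$ which vanish at $P$. Near $P$, it shrinks as $\eps$ or $R$ increases. By a diagonal argument, we restrict $m$ to a subsequence along which each $\dim_P\mathrm{Bs}(\eps,R)$ is eventually a constant $v(\eps,R)$. Put
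\[
v=\max_\eps\min_Rv(\eps,R).
\]
The maximum is attained at every sufficiently small $\eps$.

Fix one such $\eps_1$, small enough that for any fixed $a$ and large $m$, nonzero sections of $l(\eps_1)M+aqN$ have order less than $q$ at $y$. This is possible by Corollary \ref{cor: jets}(ii) and \eqref{eq: w}. For $l=l(\eps_1)$, a basis of $V_a$ is then independent in the fiber of $F^e_*(lM+aqN)$ at $y$, hence independent over $K^q$. Thus $\phi_a(P)\neq0$ whenever $\phi_a\neq0$. By \eqref{eq: RR}, $\dim V_a\geq c'q^d$ for some $c'>0$ independent of $a$ and $m$, whereas $[\Kk:\Kk^q]=q^{2d}$. So there is a constant $R_1$ such that some nonzero section $\phi=\sum\phi_a\tau^a$ of $\Ll(l(\eps_1),R_1)$ vanishes at $P$.

Choose $q_0\geq2^{r+1}R_1$ and put $j=2(rq_0+2)$. Given a rational $\eps\leq\eps_1$, choose $R'\geq R_1$ with $v(\eps/j,R')=v$. Put $\Ll=\Ll(l(\eps/j),R')$. We prove the assertion for $l=j\,l(\eps/j)$ and $R=jR'$.

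Both $\mathrm{Bs}(\eps_1,R)$ and $\mathrm{Bs}(\eps/j,R')$ have dimension $v$ at $P$. Let $W$ be a common $v$-dimensional component through $P$, with its reduced structure. It has three properties:
\begin{itemize}
\item $\phi$ vanishes on $W$;
\item a section of $j\Ll$ vanishes at $P$ if and only if it vanishes on $W$;
\item $W$ is a component of the zero set of some sections $g_1,\dots,g_{r-v}$ of $\Ll$.
\end{itemize}

\emph{Step 2: Hilbert functions.} The group scheme $\boldsymbol\mu_{q_0}$ acts on $Z$ by scaling $\tau$. Let $W'$ be the scheme-theoretic image of $\boldsymbol\mu_{q_0}\times W$. A section vanishes on $W'$ exactly when all of its weight components modulo $q_0$ vanish on $W$. So the restriction of $H^0(Z,j\Ll)$ to $W$ has dimension $\dim S$, and its restriction to $W'$ has dimension $\sum_b\dim S_b$.

Let $\ell$ be the length of $W'$ at its generic point. There $\phi$ is nilpotent. But $\phi^i\neq0$ if $iR_1<q_0$, because on a generic orbit it is a nonzero polynomial of degree less than $q_0$. Hence $\ell\geq q_0/R_1\geq2^{r+1}$.

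Write $\deg W=\Ll^v\cdot W$. Cutting repeatedly by generic members of $|\Ll|$, which are integral, gives
\begin{equation}\label{eq: upper}
\dim S\leq h^0(W,j\Ll)\leq\deg W\binom{j+v}{v}.
\end{equation}

For a lower bound, pass to the algebraic closure of $\Kk^q$. General sections $x_0,\dots,x_v$ of $\Ll$ define a finite morphism $W'\to\mathbb P^v$ of degree $\ell\deg W$, flat over $[1:0:\dots:0]$. The fiber over this point is a subscheme of the zero scheme of the $r$ sections $g_1^{q_0},\dots,g_{r-v}^{q_0},x_1^{q_0},\dots,x_v^{q_0}$. It is supported at isolated zeros, which are smooth points of $Z$ off the zero and infinity sections. At these points there is a map $\omega_Z\to\Oo(H)^{\boxtimes2}\to\Oo(\Ll)$ which is an isomorphism. By Lemma \ref{lem: interp}, the sections of $(j/2)\Ll$ surject onto the fiber. Lifts of a basis are independent on $W'$ over the polynomial ring in the $x_i$. Consequently
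\[
\sum_b\dim S_b\geq\ell\deg W\binom{j/2+v}{v}\geq2^{-v}\ell\deg W\binom{j+v}{v}.
\]
Comparison with \eqref{eq: upper} finishes the proof.
\end{proof}

\subsection{Gluing along the diagonal}
Let $\pi:\widetilde Y\to Y$ be the blow-up of $y$, with exceptional divisor $E$. By Corollary \ref{cor: jets}(ii), for each $\theta\geq1$ the formula
\[
\widetilde w_m(\pi^*D+xE)=\theta\,w_m(D)+x
\]
defines a degree on $\widetilde Y$. For a reflexive sheaf $\Ee$ with fiber $\Ee_y$ at $y$, put
\[
\Ee^{(2)}=(\Ee\otimes_k\Ee_y)\oplus(\Ee_y\otimes_k\Ee).
\]
Both summands have fiber $\Ee_y\otimes\Ee_y$ at $y$. Let $\widetilde\Ee\subset\pi^*\Ee^{(2)}$ consist of the pairs whose two entries agree along $E$.

\begin{lemma}\label{lem: glue}
Suppose that $\deg_0\Ee=0$, that all subsheaves of $\Ee$ have $\deg_0\leq0$, and that all subsheaves of rank one have $\deg_0<0$. Then there is $c>0$ such that, for any large fixed $\theta$ and all large $m$, every subsheaf of $\widetilde\Ee$ has $\widetilde w_m$-slope at most $-c$.
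\end{lemma}
\begin{proof}
In this proof, ``degree zero'' and ``stable'' refer to $\deg_0$. Fix a filtration of $\Ee$ with stable quotients of degree zero. These are locally free at $y$, and no null divisor contains $y$.

(a) \emph{An injection $\Hh\to\Ee^{\oplus s}$ from a reflexive sheaf of degree zero is the inclusion of a subbundle near $y$.} Filter $\Ee^{\oplus s}$ using the fixed filtration. Each induced graded piece of $\Hh$ has degree zero, so it vanishes or has full rank in the corresponding stable quotient. In the second case its determinant vanishes only on null divisors. Thus one Pl\"ucker coordinate of $\Hh$ is a unit at $y$.

In particular, if $\Hh$ is stable, then a map $\Hh\to\Ee^{\oplus s}$ is either zero or injective on the fiber at $y$.

(b) \emph{No nonzero saturated $\Hh\subset\Ee^{(2)}$ of degree zero has its fiber at $y$ inside the diagonal.} Suppose otherwise. We may take $\Hh$ stable. Write its first projection as $\sum_{i=1}^s\varphi_i\otimes v_i$, where $s\geq1$, the maps $\varphi_i:\Hh\to\Ee$ are linearly independent, and so are the vectors $v_i\in\Ee_y$.

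The map $(\varphi_i):\Hh^{\oplus s}\to\Ee$ is injective. If not, its kernel contains a stable reflexive subsheaf $\Hh_0$ of degree zero. By (a), any two maps $\Hh_0\to\Hh$ are proportional, since some nontrivial combination of them is not injective at $y$. This gives a relation among the $\varphi_i$.

By (a) again, there is $\xi\in\Ee_y^\vee$ which is nonzero on $\varphi_1(\Hh_y)$ and zero on $\varphi_i(\Hh_y)$ for $i>1$. Compose the second projection with $\xi\otimes1$. This is a map $\Hh\to\Ee$ whose fiber at $y$ is $x\mapsto\xi(\varphi_1x)v_1$, of rank one. Hence $\rk\Hh=1$, contrary to the hypothesis.

(c) Now let $0\neq\Hh'\subset\widetilde\Ee$, and let $\Hh\subset\Ee^{(2)}$ be the saturated subsheaf with the same generic fiber. The number $\deg_1\Hh$ is bounded above independently of $\Hh$. If $\deg_0\Hh=0$, then (a) and (b) give
\[
\widetilde w_m(\Hh')\leq\theta w_m(\Hh)-1\leq-1+o(1).
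\]
Suppose that $\deg_0\Hh\leq-1$. Embed the exterior powers of $\Ee^{(2)}$, modulo torsion, in sums of copies of a fixed line bundle $\Oo(H')$. The Pl\"ucker vector of $\Hh$ then has a nonzero coordinate in $H^0(H'-c_1(\Hh))$. So its order at $y$ is at most $w_m(H')-w_m(\Hh)$, and
\[
\widetilde w_m(\Hh')\leq(\theta-1)w_m(\Hh)+w_m(H').
\]
For $\theta\geq\deg_0H'+2$, this tends to $-\infty$ uniformly in $\Hh$. So we may take $c=1/(2\rk\widetilde\Ee)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: 2}}
Take $q_0$ from Proposition \ref{prop: overlap} and $\gamma$ from \eqref{eq: gamma}. Let $q_1$ be the product of $q_0$ and the $p$-part of $\gamma(N)$. Put
\[
\Ee_j=F^{e_1}_*(jN)\qquad(0\leq j<q_1).
\]
By Corollary \ref{cor: Y}, $\deg_0\Ee_j=0$ and all subsheaves have $\deg_0\leq0$. If $\Oo(D)\subset\Ee_j$ has $\deg_0D=0$, then $jN-q_1D$ is linearly equivalent to a sum of null divisors. So $q_1\mid j\gamma(N)$, that is, $q_0\mid j$. Hence Lemma \ref{lem: glue} applies to $\Ee_j$ whenever $q_0\nmid j$. Fix $c$ and $\theta$ which work for all such $j$.

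Let $\eps>0$ be small, and take $R,m,l$ from Proposition \ref{prop: overlap}, with $m$ large. Below, $C$ denotes constants independent of $\eps$, $R$ and $m$.

\medskip
\emph{Step 1: a matrix of relations.} Choose a $\Kk^q$-basis $s_1,\dots,s_h$ of $S$ with $s_i\in V_{a_i}\otimes V_{a_i}$. For some residue $b$ modulo $q_0$, the $s_i$ with $a_i\equiv b$ span a subspace of codimension at least $h/q_0$ in $S_b$. Complete them to a basis of $S_b$, and sort the new elements modulo $q_1$. We find a lift $b\in[0,q_1)$ and elements
\[
u_x\in V_{b_x}\otimes V_{b_x},\qquad b_x=b+q_1c'_x\qquad(1\leq x\leq h'),
\]
with $h/q_1\leq h'\leq h$, which are independent modulo the span of the $s_i$ with $a_i\equiv b\pmod{q_0}$. Write $a_i+j_i=b+q_1c_i$ with $0\leq j_i<q_1$. The integers $c_i$ and $c'_x$ are bounded in terms of $R$.

Put $\mathcal G=F^{e+e_1}_*(lM+bqN)$. On $Y\times Y$ consider
\[
\Tt=\bigoplus_{i=1}^h\Ee_{j_i}(-c_iN)^{\boxtimes2},\qquad\mathcal B=\bigoplus_{x=1}^{h'}\Oo(-c'_xN)^{\boxtimes2}.
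\]
The rule $(\psi_i^{1/q_1})_i\mapsto(\sum_i\psi_i^qs_i)^{1/qq_1}$ defines an injection $\Tt\to\mathcal G^{\boxtimes2}$. Its saturation $\Ss$ has generic fiber $S^{1/qq_1}$, so the $u_x$ define a map $\mathcal B\to\Ss$. We obtain a rational map
\[
\Phi:\mathcal B\dashrightarrow\Tt.
\]
By the choice of the $u_x$, its projection to the summands with $q_0\nmid j_i$ is injective.

Let $P$ be the degeneracy divisor of $\Tt\to\Ss$. By Cramer's rule, every minor of $\Phi$ has polar divisor at most $P$. Let $P_1,P_2$ be the restrictions of $P$ to $Y\times\{y\}$ and $\{y\}\times Y$. On either slice, $\Ss$ is a subsheaf of a sum of copies of $\mathcal G$. By Corollary \ref{cor: Y} and \eqref{eq: w}, its $w_m$-slope is at most $l\,w_m(M)/q+o(1)$. The slope of $\Tt$ on either slice is $o(1)$. Hence
\begin{equation}\label{eq: poles}
w_m(P_1),\ w_m(P_2)\leq(C\eps+o(1))h.
\end{equation}
The multiplicity $\rho$ of $P$ along the diagonal satisfies $\rho\leq\mult_yP_1\leq w_m(P_1)$.

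\medskip
\emph{Step 2: interchanging the factors.} The restrictions of $\mathcal B$ to the two slices are naturally the same sum $\mathcal B_y$ of line bundles on $Y$. Let $\Phi_1,\Phi_2$ be the restrictions of $\Phi$. Together they give
\[
(\Phi_1,\Phi_2):\pi^*\mathcal B_y\dashrightarrow\bigoplus_i\pi^*\big(\Ee_{j_i}^{(2)}(-c_iN)\big).
\]
Let $\mathcal B^\circ\subset\pi^*\mathcal B_y$ be the subsheaf mapped into $\bigoplus_i\widetilde\Ee_{j_i}(-c_i\pi^*N)$. It has rank $h'$. We claim that the degeneracy divisor of this inclusion is at most $\pi^*(P_1+P_2)+2\rho E$.

Over a discrete valuation ring, Smith normal form shows that the colength of the lattice on which a matrix is integral is the largest pole order of its minors. So the regularity of $\Phi_1$ and $\Phi_2$ costs at most $\pi^*(P_1+P_2)$.

Next apply Smith normal form at the exceptional divisor of the blow-up of the diagonal. In local frames, it gives $\Phi=\Phi'+\Phi''$, where $\Phi'$ is regular and $\rk\Phi''\leq\rho$. The interchange of factors acts by $-1$ on the normal bundle of the diagonal, so it is the identity on this exceptional divisor. Thus $\Phi_1-\Phi_2$ is the sum of a matrix vanishing along $E$ and a matrix of rank at most $2\rho$. On the lattice where both maps are regular, agreement along $E$ therefore imposes at most $2\rho$ further conditions. This proves the claim.

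\medskip
\emph{Step 3: comparison of degrees.} By the claim and \eqref{eq: poles},
\[
\widetilde w_m(\mathcal B^\circ)\geq\theta\big(w_m(\mathcal B_y)-w_m(P_1)-w_m(P_2)\big)-2\rho\geq-(C\eps+o(1))h.
\]
On the other hand, $\mathcal B^\circ$ injects into the sum of the sheaves $\widetilde\Ee_{j_i}(-c_i\pi^*N)$ with $q_0\nmid j_i$. By Lemma \ref{lem: glue} and \eqref{eq: w},
\[
\widetilde w_m(\mathcal B^\circ)\leq(-c+o(1))h'\leq(-c/q_1+o(1))h.
\]
Letting $m\to\infty$, we get $c/q_1\leq C\eps$. This is false for small $\eps$, since $c$, $q_1$ and $C$ do not depend on $\eps$. So $N$ is numerically effective.\qed

\section{Non-vanishing of the anticanonical divisor}\label{sec: lin}

\subsection{Setting}
Let $X$ be as in Theorem \ref{thm: 1}, and put $N=-K_X$. We use the structure of $a_X$ to pass from numerical to linear equivalence.

By \cite[Theorem 4.1, Proposition 3.4 and its proof]{FZ26}, the morphism $a_X$ is flat. Moreover, there are an $a_X$-ample divisor $B$, an isogeny $\pi:A'\to\Alb(X)$ and a finitely generated torsion-free subgroup $\Lambda\subset\Pic^0(A')$ such that, for all $i>0$:
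\begin{itemize}
\item $a_{X*}\Oo_X(iB)$ is a direct sum of unipotent bundles twisted by elements of $\Pic^0$;
\item $\pi^*a_{X*}\Oo_X(iB)$ is a direct sum of line bundles in $\Lambda$.
\end{itemize}
Maps between line bundles in $\Lambda$ are scalar or zero. Hence $X\times_{\Alb(X)}A'$ is the bundle associated with the torsor $\operatorname{Spec}\bigoplus_{\Ll\in\Lambda}\Ll$ and an action of the torus $T=\operatorname{Hom}(\Lambda,\mathbb G_m)$ on a fiber. By the first property the grading descends, so $T$ acts on $X$ over $\Alb(X)$.

The relative dualizing sheaf is associated with that of the fiber. So the weight zero part of $\pi^*a_{X*}\Oo_X(mN)$ is a trivial bundle. Let $\Sigma\subset\Lambda_\Qq$ be the set of all $\chi/m$ such that, for some $Q\in\Pic^0(\Alb(X))$, the divisor $mN+a_X^*Q$ has a nonzero section of weight $\chi$. Multiplying sections shows that $\Sigma$ is closed under rational convex combinations. A section of weight zero forces $\pi^*Q$ to be trivial, and so $Q$ to be torsion. It therefore suffices to prove that $0\in\Sigma$.

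\subsection{Proof of Theorem \ref{thm: 1}}
By Theorem \ref{thm: 2}, $\Sigma\neq\emptyset$. If $T$ acts trivially on $X$, then $\Sigma=\{0\}$ and we are done. Assume that it acts nontrivially.

For a general cocharacter $\lambda$ of $T$, the open Bia\l ynicki-Birula cell \cite{BB73} is an affine space bundle $X_\lambda\to Z_\lambda$ over a smooth component $Z_\lambda$ of $X^T$. Let $\chi_\lambda$ be the weight of $N$ along $Z_\lambda$. It is the sum of the tangent weights, so $\langle\lambda,\chi_\lambda\rangle>0$. Thus $\chi_\lambda\neq\chi_{-\lambda}$, and $0$ lies in the convex hull of the finitely many $\chi_\lambda$. We show that each $\chi_\lambda$ belongs to $\Sigma$.

Let $D$ be a linearized line bundle. A section $s$ of $D|_{Z_\lambda}$ has a unique extension $\tilde s$ to $X_\lambda$ of the same weight. If $D$ is nef, then $\tilde s$ is regular on $X$. For ample $D$, this holds because a power of $s$ extends to a semi-invariant section on $X$. For nef $D$, apply the ample case to $s^is_0$ for all $i$, where $s_0$ is a nonzero section of $A|_{Z_\lambda}$ and $A$ is a linearized ample divisor.

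Suppose that $N|_{Z_\lambda}\not\equiv0$. Then $h^0(Z_\lambda,A+iN)\geq ci$ by \eqref{eq: RR}. Extend these sections, and multiply them by the extension of a nonzero section of $A+(m-i)N$ on $Z_{-\lambda}$. Different values of $i\in[0,m]$ give different weights. So $h^0(X,2A+mN)\geq cm^2/2$, contradicting $\nu(X,N)=1$.

Hence $mN|_{Z_\lambda}$ is algebraically trivial for some $m>0$. Its pull-back to $X_\lambda$ extends to an algebraically trivial line bundle on $X$, which comes from $\Alb(X)$. So $(mN+a_X^*Q)|_{Z_\lambda}$ is trivial for some $Q\in\Pic^0(\Alb(X))$. A trivializing section extends to a section of weight $m\chi_\lambda$ on $X$. Thus $\chi_\lambda\in\Sigma$, and consequently $0\in\Sigma$.\qed

\end{document}
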